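# Closing Geodesics in Hölder and Log-Lipschitz Topologies: A Transverse Control Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** The closing problem for geodesic flows asks whether a small change of a Riemannian metric can produce a closed geodesic near a given unit vector. In dimension $n\ge3$, a positive answer has been known only for $C^1$-small changes. We solve the problem in $C^{1,\alpha}$ for every $\alpha<1$, and in the stronger topology that controls first derivatives in the log-Lipschitz norm. The change is conformal, and the closed geodesics obtained are hyperbolic, locally minimizing and equidistributed. For a generic metric in the log-Lipschitz class, closed geodesics are therefore dense and the geodesic flow is transitive. The proof treats the conformal factor as a transverse control and a transverse penalty in a moving frame. The $C^2$ topology itself is not reached: a perturbation of $C^1$-size $\eta$ has $C^2$-size $O(|\log\eta|^b)$, where $b>2/(2n-3)$ is arbitrary. Two examples are given, one on mechanical systems and one on sharpness.

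## I. Introduction

Recurrence is unavoidable in a conservative system with compact phase space, but exact periodicity is not. Closing lemmas turn the first into the second by a small perturbation. Pugh [2] proved the basic result for vector fields, and Pugh and Robinson [3] extended it to $C^2$-small perturbations of Hamiltonians. The connecting lemmas of Hayashi [4] and of Bonatti and Crovisier [5] join different orbits and lead to generic transitivity.

Geodesic flows are not covered by these results, and their closing problem has been open since [3]. A change of the metric near a point acts on every geodesic through that point, whatever its direction. A perturbation meant to close a long orbit therefore also deflects its other passages.

Several related results are known. Irie [6] proved that the closed geodesics of a $C^\infty$-generic metric on a surface are dense in the surface. In higher dimensions, Liokumovich and Staffa [7] obtained generic density of stationary geodesic nets. Orbits in Aubry sets were closed by Figalli and Rifford [8] under regularity assumptions, and by Contreras [9] on surfaces. For an arbitrary vector in dimension $n\ge3$, the best result we know of is Rifford's closing lemma in the $C^1$ topology [10].

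The persistence step of the present paper adapts the treatment of periodic orbits by Beck and Sakamoto [1]. They use a moving orthonormal frame and penalize only the transverse deviation from the orbit. A periodic Riccati equation then yields both hyperbolicity and a local solution of a Hamilton–Jacobi equation. A conformal factor fits this scheme. In the moving frame, its linear part is a control input and its quadratic part is a transverse penalty. We use the former to close a curve, and the latter to make the closed geodesic survive further perturbations.

The frame is valid only in a thin tube, and the tube around a long curve meets the curve again. Three further tools deal with this. The first is a random closed pseudo-orbit, which spends only about logarithmic time in any thin geodesic tube. The second is a repulsive energy, whose minimization separates the strands. The third is a steering lemma that switches off the control wherever strands remain close.

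The main result is Theorem 1, and its generic consequences form Theorem 2. There are three differences from [10].

- The topology is improved from $C^1$ to every $C^{1,\alpha}$ with $\alpha<1$, and to a class in which geodesics are determined by their initial conditions.
- One closed geodesic passes near any finite set of prescribed vectors, so the result is also a connecting lemma.
- For $n\ge4$, the change of curvature is small in every $L^p$ with $p<\infty$.

We do not prove the $C^2$ closing lemma, and we do not treat surfaces.

The paper is organized as follows. The problem is formulated in § II. The pseudo-orbit is constructed in § III, and its strands are separated in § IV. The conformal factor is built in § V. Examples and conclusions follow in §§ VI and VII, and the Appendix proves a trace inequality.

## II. Problem Statement

### A. Geodesic flow and norms

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge3$. After multiplying $g$ by a constant, we assume that its injectivity radius exceeds $100$. Let $\pi:SM\to M$ be the unit tangent bundle, equipped with the Sasaki metric, and put $q=\dim SM=2n-1$. The geodesic flow $\varphi_t$ preserves the normalized volume $m$ of $SM$, the Liouville measure. We write $\|\cdot\|$ for the norm of $L^2(m)$.

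Norms of functions on $M$ refer to a fixed finite atlas. We consider the moduli

$$\omega(\rho)=\rho^\alpha\quad(0<\alpha<1)\qquad\text{and}\qquad\omega(\rho)=\rho\log(e/\rho),\tag{1}$$

and the norms

$$\|f\|_{1,\omega}=\|f\|_{C^1}+\sup_{0<|x-x'|\le1}\frac{|df(x)-df(x')|}{\omega(|x-x'|)}.$$

Let $\mathcal F_\omega$ be the completion of $C^\infty(M)$ in this norm.

Unit tangent bundles of conformal metrics are identified by rescaling vectors. For a closed geodesic $\gamma$, let $\mu_\gamma$ be the normalized arclength measure on its tangent lift. We call $\gamma$ *locally minimizing* if no closed curve sufficiently close to it in the uniform distance is shorter.

### B. Moving orthonormal frame and conformal control

Let $\gamma$ be a regular curve, with curvature vector $\kappa=(\nabla_t\dot\gamma)^\perp/|\dot\gamma|^2$. An orthonormal frame $e_1,\dots,e_{n-1}$ normal to $\gamma$ gives local coordinates

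$$\Psi(t,y)=\exp_{\gamma(t)}\Big(\sum_i y_ie_i(t)\Big).\tag{2}$$

Up to parametrization, $\gamma$ is a geodesic of $e^{2f}g$ if and only if

$$\kappa=(\nabla f)^\perp\quad\text{along }\gamma.\tag{3}$$

Thus the part of $f$ that is linear in $y$ steers the curve. The quadratic part leaves (3) unchanged and enters the transverse linearized equation.

**Problem 1.** Given $v\in SM$, find smooth functions $f$, arbitrarily small in $\|\cdot\|_{1,\omega}$, such that $e^{2f}g$ has a closed geodesic whose tangent lift passes arbitrarily near $v$.

**Remark 1.** With the $C^1$ norm, this is the problem solved in [10]. With $\omega(\rho)=\rho$, it is the $C^2$ closing problem.

### C. Solution approach

Fix $b>2/(2n-3)$. We can then choose $\sigma<n$ with $b(\sigma-\frac32)>1$. For small $\eta>0$, put

$$L=|\log\eta|\,\log|\log\eta|,\qquad T=\lceil L\eta^{-2}\rceil,\qquad H=|\log\eta|^b,\qquad r=\eta/H.$$

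As $\eta\to0$,

$$LH^{3/2-\sigma}\to0,\qquad \eta^{-A}e^{-\epsilon L}\to0\quad\text{for all }A,\epsilon>0.\tag{4}$$

Constants denoted by $C$ do not depend on $\eta$.

We construct a closed curve of length about $T$ and curvature $O(\eta)$. Its curvature vanishes wherever another strand comes closer than $3r$. Equation (3) can then be solved in a tube of radius $r$, with second derivatives of size $O(\eta/r)=O(H)$.

## III. Construction of a Sparse Closed Pseudo-Orbit

Choose a maximal $\eta$-separated subset of $SM$. Around each of its points, take a standard bump function equal to $1$ on the $\eta$-ball and supported in the $2\eta$-ball. Dividing by the square root of the sum of their squares gives smooth functions $\zeta_\nu$ with

$$\sum_\nu\zeta_\nu^2=1,\qquad\sum_\nu|\nabla\zeta_\nu|^2\le C\eta^{-2},\qquad\int\zeta_\nu^2\,dm\ge\eta^q/C.$$

Define

$$k(z,z')=\sum_\nu\frac{\zeta_\nu^2(z)\,\zeta_\nu^2(z')}{\int\zeta_\nu^2\,dm},\qquad Pu(z)=\int k(\varphi_1z,z')\,u(z')\,dm(z').$$

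The kernel $k$ is symmetric, has integral one in each variable, and is bounded by $C\eta^{-q}$. It vanishes when $d(z,z')>4\eta$. The operator $P$ preserves constants and means.

**Lemma 1.** There is $c_0>0$, independent of $\eta$, such that

$$\|Pu\|^2+c_0\eta^2\|\nabla Pu\|^2\le\|u\|^2\qquad\text{for all }u\in L^2(m).\tag{5}$$

*Proof.* Let $u_\nu$ be the mean of $u$ with weight $\zeta_\nu^2$, and put $Ku=\sum\zeta_\nu^2u_\nu$. By Jensen's inequality,

$$\|Ku\|^2\le\sum_\nu\int\zeta_\nu^2u_\nu^2\,dm=\|u\|^2-\sum_\nu\int\zeta_\nu^2(u-u_\nu)^2\,dm.$$

Since $\sum\zeta_\nu\nabla\zeta_\nu=0$, we have $\nabla Ku=2\sum\zeta_\nu(u_\nu-u)\nabla\zeta_\nu$. Hence

$$|\nabla Ku|^2\le C\eta^{-2}\sum_\nu\zeta_\nu^2(u-u_\nu)^2.$$

This proves (5) for $K$. Finally, $Pu=(Ku)\circ\varphi_1$, and $\varphi_1$ preserves $m$ and has bounded derivative. ∎

For a unit-speed geodesic $c:[-2,2]\to M$ and $0<s<1$, let

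$$w_{c,s}(z)=\big|\{t\in[0,1]:d(\pi\varphi_tz,\,c([-2,2]))\le s\}\big|.$$

This is the time that the unit segment starting at $z$ spends in the $s$-tube around $c$. The following inequality is proved in the Appendix.

**Lemma 2.** There is $C$, independent of $c$ and $s$, such that every smooth $u$ satisfies

$$\int w_{c,s}\,u^2\,dm\le Cs^2\big(\|\nabla u\|^2+\|u\|^2\big).\tag{6}$$

We combine the two lemmas through the standard Feynman–Kac bound for nonreversible Markov processes; see, e.g., [11].

**Proposition 1.** Fix $v\in SM$ and $R>0$. For all small $\eta$, there is a sequence $(z_j)_{j\in\mathbb Z/T\mathbb Z}$ in $SM$ with $z_0=v$ such that:

1. $d(\varphi_1z_j,z_{j+1})\le4\eta$ for all $j$;
2. $\sum_jw_{c,R\eta}(z_j)\le C_RL$ for every unit-speed geodesic $c:[-2,2]\to M$;
3. $T^{-1}\sum_j\delta_{z_j}\to m$ weakly as $\eta\to0$.

*Proof.* (Step 1) *A random loop.* Set $z_0=z_T=v$. On $(z_1,\dots,z_{T-1})$, consider the measure with density $\prod_{j=0}^{T-1}k(\varphi_1z_j,z_{j+1})$. Item 1 holds almost everywhere for it.

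Put $k_+(z)=k(\varphi_1v,z)$ and $k_-(z)=k(\varphi_1z,v)$. Both are probability densities with $L^2$ norm at most $C\eta^{-q/2}$. The total mass of our measure is

$$Z=\langle k_+,P^{T-2}k_-\rangle.$$

By (5) and Poincaré's inequality on the connected manifold $SM$, the norm of $P$ on functions of mean zero is at most $(1+\eta^2/C)^{-1/2}$. Hence $|Z-1|\le C\eta^{-q}e^{-L/C}\to0$. Dividing by $Z$ gives a probability $\mathbb P$.

For a bounded function $h$, we have

$$\mathbb E\exp\sum_{j=1}^{T-2}h(z_j)=Z^{-1}\langle k_+,(e^hP)^{T-2}k_-\rangle.$$

Consequently, for $A\ge0$,

$$\|e^hP\|^2\le1+A\eta^2\quad\Longrightarrow\quad\mathbb E\exp\sum_{j=1}^{T-2}h(z_j)\le C\eta^{-q}e^{AL}.\tag{7}$$

(Step 2) *Time spent in tubes.* Fix $R'>0$, and put $w=w_{c,R'\eta}$ and $U=Pu$. Since $0\le w\le1$, we have $e^{2\lambda w}\le1+C\lambda w$ for $0<\lambda\le1$. By (6),

$$\|e^{\lambda w}U\|^2\le\|U\|^2+C\lambda R'^2\eta^2\big(\|\nabla U\|^2+\|U\|^2\big).$$

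If $\lambda$ is small in terms of $R'$, then (5) bounds the right side by $(1+\eta^2)\|u\|^2$. Markov's inequality and (7) give

$$\mathbb P\Big(\sum_{j=1}^{T-2}w(z_j)>2L/\lambda\Big)\le C\eta^{-q}e^{-L}.$$

Apply this to the $O(\eta^{-q})$ segments whose initial vectors form an $\eta$-net of $SM$. By (4), the probability that any of these events occurs tends to zero. For $R'=R+C$, the $R\eta$-tube of an arbitrary segment lies in the $R'\eta$-tube of one of these segments. The two omitted indices contribute at most $2$. Thus item 2 holds with probability tending to one.

(Step 3) *Equidistribution.* Let $h$ be smooth with mean zero, and let $\bar U$ be the mean of $U$. Poincaré's inequality gives

$$\int hU^2\,dm=\int h\,(U^2-\bar U^2)\,dm\le C_h\|U\|\,\|\nabla U\|.$$

For $0<\lambda\le1$, expand the exponential and use Young's inequality and (5):

$$\|e^{\lambda\eta^2h}U\|^2\le\|U\|^2+c_0\eta^2\|\nabla U\|^2+C_h\lambda^2\eta^2\|U\|^2\le(1+C_h\lambda^2\eta^2)\|u\|^2.$$

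Given $\epsilon>0$, it follows from (7) that

$$\mathbb P\Big(\sum_{j=1}^{T-2}h(z_j)>\epsilon T\Big)\le C\eta^{-q}e^{(C_h\lambda^2-\lambda\epsilon)L}.$$

This tends to zero when $\lambda$ is small enough. The same holds for $-h$. The empirical measures therefore converge to $m$ in probability, and we can select sequences satisfying all three items. ∎

## IV. Proof that the Strands Can Be Separated

Put $c_j(t)=\pi\varphi_{t-j}z_j$. Let $\vartheta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Define $\gamma_0:\mathbb R/T\mathbb Z\to M$ by

$$\gamma_0(t)=\exp_{c_j(t)}\Big(\vartheta(t-j)\exp_{c_j(t)}^{-1}c_{j+1}(t)\Big),\qquad t\in[j,j+1].$$

This is a smooth closed curve. On $[j-20,j+20]$ it is $O(\eta)$-close to $c_j$ in $C^4$, with constants independent of $R$.

Below, $|t-t'|$ denotes distance in $\mathbb R/T\mathbb Z$. The close encounters between different strands form the set

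$$\mathcal D=\{(t,t'):|t-t'|\ge5,\ d(\gamma_0(t),\gamma_0(t'))\le10\eta\}.$$

Suppose that $(t,t')\in\mathcal D$, with $t\in[j-1,j+1]$ and $t'\in[i,i+1]$. Then $d(c_i(t'),c_j(t))\le R\eta$ for a constant $R$ depending only on $g$. We use this $R$ in Proposition 1.

By item 2 of that proposition, the possible values of $t'$ have total measure at most $CL$. For each of them, the possible values of $t$ have measure at most $C\eta$. Hence

$$\big|\{(t,t')\in\mathcal D:t\in[j-1,j+1]\}\big|\le CL\eta\qquad\text{for every }j.\tag{8}$$

We now displace the curve in moving frames. Fix a smooth even function $\psi:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Let $E_j(t):\mathbb R^n\to T_{\gamma_0(t)}M$ be a parallel orthonormal frame over $[j-1,j+1]$. Let $B\subset\mathbb R^n$ be the closed ball of radius $\eta$ about the origin. For $a=(a_j)\in B^T$, put

$$\gamma^a(t)=\exp_{\gamma_0(t)}\Big(\sum_j\psi(t-j)E_j(t)a_j\Big).$$

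Each $\gamma^a$ is within $2\eta$ of $\gamma_0$, and is $O(\eta)$-close to it in $C^4$. We select $a$ by means of a repulsive energy similar to the knot energies of [12]:

$$\mathcal E(a)=\iint_{\mathcal D}d(\gamma^a(t),\gamma^a(t'))^{-\sigma}\,dt\,dt'.$$

**Lemma 3.** Suppose that $\lambda=\psi(t-j)>0$. Let $a'$ be obtained from $a$ by replacing $a_j$ with a uniformly distributed point of $B$. Then, for every $x\in M$,

$$\mathbb E\,d(\gamma^{a'}(t),x)^{-\sigma}\le C\big(\lambda\eta+d(\gamma^a(t),x)\big)^{-\sigma}.$$

*Proof.* The point $\gamma^{a'}(t)$ lies within $3\lambda\eta$ of $\gamma^a(t)$, and its law has density at most $C(\lambda\eta)^{-n}$. If $d(\gamma^a(t),x)\ge6\lambda\eta$, the old and new distances to $x$ are comparable. Otherwise the expectation is at most

$$C(\lambda\eta)^{-n}\int_0^{9\lambda\eta}\rho^{n-1-\sigma}\,d\rho\le C(\lambda\eta)^{-\sigma},$$

because $\sigma<n$. ∎

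By Lemma 3, the mean of $\mathcal E$ over $B^T$ is finite. By Fatou's lemma, $\mathcal E$ is lower semicontinuous. It therefore attains a finite minimum. Let $\gamma_1$ be a minimizing curve, and define its *clearance* by

$$\Delta(t)=\min_{|t'-t|\ge6}d(\gamma_1(t),\gamma_1(t')).$$

The speed of $\gamma_1$ is $1+O(\eta)$. Shifting $t$ and $t'$ together shows that $\Delta$ is $3$-Lipschitz.

**Proposition 2.** For every $j$,

$$\big|\{t\in[j-1,j+1]:\Delta(t)\le10r\}\big|\le CLH^{1-\sigma}.$$

*Proof.* We localize the energy by the hole-filling method [13]. For $k\ge1$, let $I_k$ be the image of $[j-k,j+k]$ in $\mathbb R/T\mathbb Z$. Let $S_k$ be the part of the minimal energy contributed by pairs with $t\in I_k$ or $t'\in I_k$.

Replace all $a_i$ with $i\in I_k$ by independent uniform points of $B$. Points of the curve outside $I_{k+1}$ do not move. For $(t,t')\in\mathcal D$, the two points depend on disjoint sets of at most two parameters each.

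Apply Lemma 3 to these parameters one at a time. The expected new integrand is at most $C_1$ times the old one, for a constant $C_1>1$. If $t$ or $t'$ lies in $I_k$, one of the resampled parameters has coefficient $\lambda=1$. Integrating first in that parameter bounds the expected integrand by $C\eta^{-\sigma}$.

The expected new energy is at least the minimum. Together with (8), this gives

$$S_{k+1}\le C_1(S_{k+1}-S_k)+CkL\eta^{1-\sigma}.$$

Hence

$$S_k\le(1-1/C_1)S_{k+1}+CkL\eta^{1-\sigma}.$$

This holds for all $k$, including those for which $I_k$ is the whole circle. The sequence $S_k$ is bounded, so iteration yields $S_1\le CL\eta^{1-\sigma}$.

Suppose now that $\Delta(t)\le10r$, with the minimum attained at $t'$. Whenever $|t''-t'|\le r$, we have $(t,t'')\in\mathcal D$ and $d(\gamma_1(t),\gamma_1(t''))\le12r$. The integral of the energy density over these $t''$ is at least $r^{1-\sigma}/C$. The measure of such $t$ in $I_1$ is therefore at most $CS_1r^{\sigma-1}\le CLH^{1-\sigma}$. ∎

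## V. Existence of the Solution to the Closing Problem

### A. Steering where the strands are separated

We first remove the curvature from the places with small clearance. The curve must move by at most $r$, so that the clearance elsewhere is retained.

**Lemma 4.** For small $\eta$, there is a smooth closed curve $\gamma:\mathbb R/T\mathbb Z\to M$ such that:

1. $d(\gamma(t),\gamma_1(t))\le r$, and $\gamma$ is $O(\eta)$-close to $\gamma_1$ in $C^2$;
2. its acceleration $A=\nabla_t\dot\gamma$ is supported in $\{\Delta\ge5r\}$;
3. in charts, $|A^{(k)}|\le C\eta r^{-k}$ for $k=0,1,2$.

*Proof.* Divide the parameter circle into intervals of length $\ell=1/\lceil N\sqrt H\rceil$, where $N$ is a large constant.

Mollify the indicator function of $\{\Delta>7r\}$ with a kernel supported in $[-r/2,r/2]$. Multiply the result by a cutoff that vanishes near the division points and equals $1$ at distance at least $r$ from them. We obtain a function $0\le\chi\le1$, supported in $\{\Delta\ge5r\}$, with $|\chi^{(k)}|\le Cr^{-k}$ for $k\le2$. By Proposition 2 and (4), the proportion of each interval on which $\chi\ne1$ is at most

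$$\epsilon_\eta=(CLH^{1-\sigma}+2r)/\ell\longrightarrow0.$$

Consider one interval, written as $[0,\ell]$, and work in a chart. The acceleration $A_1$ of $\gamma_1$ has $C^2$ norm $O(\eta)$. For $u=(u_0,u_1)\in\mathbb R^{2n}$ with $|u|\le\eta$, solve

$$\ddot x+\Gamma(x)(\dot x,\dot x)=\chi(t)\Big(A_1(t)+u_0+\frac t\ell u_1\Big)\tag{9}$$

with the initial position and velocity of $\gamma_1$. Here $\Gamma$ denotes the Christoffel symbols. For $\xi=x-\gamma_1$, Gronwall's inequality gives

$$|\ddot\xi|\le C\eta,\qquad|\dot\xi|\le C\eta\ell,\qquad|\xi|\le C\eta\ell^2\le Cr/N^2.\tag{10}$$

These constants do not depend on $N$. We fix $N$ so that the displacement is at most $r$.

Subtracting the equations for $x$ and $\gamma_1$ gives $\ddot\xi=u_0+(t/\ell)u_1+e(t)$, where the mean of $|e|$ over $[0,\ell]$ is at most $C(\epsilon_\eta+\ell)\eta$. Consequently, uniformly in $u$,

$$\Big(\frac{\dot\xi(\ell)}{\ell},\frac{\xi(\ell)}{\ell^2}\Big)=\Big(u_0+\frac{u_1}2,\ \frac{u_0}2+\frac{u_1}6\Big)+o(\eta).$$

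The left side is continuous in $u$, and the linear map on the right is invertible. Brouwer's fixed point theorem gives $u$ with $|u|\le\eta$ and $\xi(\ell)=\dot\xi(\ell)=0$.

Make this replacement on every interval. Near a division point, the two adjacent pieces are geodesics with the same position and velocity, so they join smoothly. The three items follow from (9) and (10). ∎

**Proposition 3.** There is $f_1\in C^\infty(M)$, vanishing on $\gamma$, such that $\gamma$ is a geodesic of $e^{2f_1}g$ up to parametrization, and

$$\|f_1\|_{C^1}\le C\eta,\qquad\|f_1\|_{C^2}\le CH,\qquad\operatorname{vol}(\operatorname{supp}f_1)\le CTr^{n-1}.$$

*Proof.* Consider the normal discs of radius $r$ along $\gamma$. Discs with $0<|t-t'|\le6$ are disjoint, because the corresponding arc is $C^2$-close to an embedded geodesic segment.

If $t\in\operatorname{supp}\kappa$ and $|t-t'|\ge6$, Lemma 4 gives $d(\gamma(t),\gamma(t'))\ge3r$. A disc over $\operatorname{supp}\kappa$ therefore meets no other disc. We may define

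$$f_1(\exp_{\gamma(t)}y)=\langle\kappa(t),y\rangle\,\psi(|y|/r),\qquad y\perp\dot\gamma(t),\quad|y|\le r,$$

and extend it smoothly by zero. Along the whole curve, $f_1=0$ and $\nabla f_1=\kappa$. Thus (3) holds.

For the estimates, construct the frame in (2) by the Gram–Schmidt procedure in a chart. By Lemma 4, $|\dot e_i|\le C$ and $|\ddot e_i|\le CH$. In the second derivatives of $\Psi$, the term $\ddot e_i$ is always multiplied by $y_i$, and $rH=\eta$. Hence $\Psi$ and its local inverses are uniformly bounded in $C^2$ on $|y|\le r$.

The components of $\kappa$ in this frame satisfy $|\kappa_i^{(k)}|\le C\eta r^{-k}$ for $k\le2$. Derivatives of $f_1$ of order $k\le2$ are therefore $O(\eta r^{1-k})$. The support lies in a tube of radius $r$ around a curve of length $O(T)$. ∎

### B. Transverse penalty and the Riccati inequality

The next step adapts the mechanism of [1]. For our purpose, strict Riccati and Hamilton–Jacobi inequalities suffice. A quadratic potential was also used in [14] to make an already minimizing periodic orbit hyperbolic.

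**Proposition 4.** Let $\gamma$ be a closed geodesic of a smooth metric $g_1$ whose sectional curvatures are bounded in absolute value by $k_0$. For small $\rho>0$, there is a smooth function $f_2$, vanishing on $\gamma$ and supported in its $\rho$-neighborhood, with the following properties.

1. As $\rho\to0$, we have $\|f_2\|_{C^1}\to0$, and the $g_1$-Hessian of $f_2$ is bounded by $C(k_0+2)+o(1)$, where $C$ depends only on $n$.
2. The curve $\gamma$ is a hyperbolic, locally minimizing geodesic of $g_2=e^{2f_2}g_1$.
3. Every $C^1$ metric sufficiently $C^1$-close to $g_2$ has a locally minimizing closed geodesic. These geodesics converge to $\gamma$ in $C^1$ as the metrics converge to $g_2$.

*Proof.* (Step 1) *The penalty.* Traverse $\gamma$ once by arclength, and let $\lambda$ be its length. By uniqueness for the geodesic equation, $\gamma$ is nowhere tangent to itself. It therefore has finitely many self-intersections.

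Put $\Lambda=k_0+2$. Choose a smooth function $\chi:\mathbb R/\lambda\mathbb Z\to[0,1]$ that vanishes near the parameters of the self-intersections. We can require its mean $\bar\chi$ to satisfy

$$\Lambda(1-\bar\chi)\le\tfrac12,\qquad\Lambda\lambda(1-\bar\chi)\le\tfrac12.$$

In the coordinates (2) for $g_1$, set

$$f_2(t,y)=\tfrac12\Lambda\chi(t)|y|^2\psi(|y|/\rho).$$

For small $\rho$ this defines a smooth function on $M$, vanishing with its differential on $\gamma$. In its Hessian, the terms containing derivatives of $\chi$ or second derivatives of the coordinates tend to zero with $\rho$. This proves item 1.

(Step 2) *The Riccati inequality.* Let $\mathcal R(t)$ be the Jacobi operator of $g_1$ along $\gamma$. The normal Jacobi equation for $g_2$ is

$$\xi''=(\Lambda\chi I-\mathcal R)\xi.$$

Define the periodic function $p(t)=\Lambda\int_0^t(\chi-\bar\chi)$. Then $|p|\le\frac12$, and

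$$\Lambda\chi-\dot p-p^2-k_0=\Lambda\bar\chi-p^2-k_0\ge1.$$

Thus

$$(\dot p+p^2)I+\mathcal R\le(\Lambda\chi-1)I.\tag{11}$$

For every complex normal Jacobi field, (11) gives

$$\frac d{dt}\big(\operatorname{Re}\langle\xi,\xi'\rangle-p|\xi|^2\big)\ge|\xi'-p\xi|^2+|\xi|^2.$$

A Floquet multiplier of modulus one would give a nonzero field for which the expression in parentheses is periodic. That is impossible, so $\gamma$ is hyperbolic.

(Step 3) *The Hamilton–Jacobi inequality.* Pull the metrics back to a thin closed disc bundle $\mathcal T$ in the normal bundle of $\gamma$. Put

$$V(t,y)=t+\tfrac12p(t)|y|^2.$$

Then $dV$ is a closed form on $\mathcal T$, with integral $\lambda$ over the zero section. In a parallel frame, the inverse of $g_1$ has entries

$$g_1^{tt}=1+\langle\mathcal Ry,y\rangle+O(|y|^3),\qquad g_1^{ti}=O(|y|^2),\qquad g_1^{ij}=\delta_{ij}+O(|y|^2).$$

Therefore

$$|dV|_{g_2}^2=1+(\dot p+p^2-\Lambda\chi)|y|^2+\langle\mathcal Ry,y\rangle+O(|y|^3).$$

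By (11), after shrinking $\mathcal T$ we have $|dV|_{g_2}\le1-|y|^2/4$. Every rectifiable loop $c$ in $\mathcal T$ homotopic to the zero section thus satisfies

$$\operatorname{length}_{g_2}(c)\ge\lambda+\tfrac14\int_c|y|^2\,ds.\tag{12}$$

Loops uniformly close to $\gamma$ lift to such loops. This completes item 2.

(Step 4) *Persistence.* Let $g^{(i)}\to g_2$ in $C^1$. By compactness, there is a shortest $g^{(i)}$-loop $c_i$ in $\mathcal T$ homotopic to the zero section. Its $g_2$-length tends to $\lambda$.

Since $|y|$ is Lipschitz along $c_i$, inequality (12) implies $\max_{c_i}|y|\to0$. For large $i$, the loop lies in the interior of $\mathcal T$ and is locally minimizing. By the classical regularity of minimizers for a $C^1$ metric, it is a $C^2$ solution of the geodesic equation.

In $g_2$-arclength, $dV(\dot c_i)\le1$, and the integral of $1-dV(\dot c_i)$ tends to zero. After a shift of parameter, $c_i$ therefore converges uniformly to $\gamma$. In the geodesic parametrizations the second derivatives are uniformly bounded, so the convergence holds in $C^1$. ∎

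### C. Main results

**Theorem 1.** Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$. Let $v\in SM$ and $b>2/(2n-3)$. For every sufficiently small $\eta>0$, there are $f_\eta\in C^\infty(M)$ and a closed geodesic $\gamma_\eta$ of $e^{2f_\eta}g$ such that:

1. $\|f_\eta\|_{C^1}\le C\eta$ and $\|f_\eta\|_{C^2}\le C|\log\eta|^b$;
2. the tangent lift of $\gamma_\eta$ passes within $C\eta$ of $v$, and $\mu_{\gamma_\eta}\to m$ as $\eta\to0$;
3. $\gamma_\eta$ is hyperbolic and locally minimizing, and it persists as in item 3 of Proposition 4;
4. if $n\ge4$, then $f_\eta\to0$ in $W^{2,p}$ for every $p<\infty$.

If $b<1$, which is always an admissible choice, then $\|f_\eta\|_{1,\omega}\to0$ for every modulus in (1). Hence Problem 1 has a solution for all these moduli.

*Proof.* Take $\gamma$ and $f_1$ from Lemma 4 and Proposition 3. The metric $g_1=e^{2f_1}g$ is $C^1$-close to $g$ and has curvature $O(H)$. Apply Proposition 4 with $\rho$ so small that $\rho\le r$, $\|f_2\|_{C^1}\le\eta$ and $\|f_2\|_{C^2}\le CH$. Put $f_\eta=f_1+f_2$, and let $\gamma_\eta$ be $\gamma$ parametrized by arclength. Items 1 and 3 follow.

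On $[j,j+1]$, the velocity of $\gamma$ is $O(\eta)$-close to $\varphi_{t-j}z_j$. In particular, it starts within $C\eta$ of $v$. Also, $f_\eta$ vanishes on $\gamma$. For a continuous function $F$ on $SM$, Proposition 1 and the invariance of $m$ therefore give

$$\int F\,d\mu_{\gamma_\eta}=\frac1T\sum_j\int_0^1F(\varphi_tz_j)\,dt+o(1)\longrightarrow\int F\,dm.$$

This proves item 2.

The support of $f_\eta$ has volume at most $CL\eta^{n-3}$. Hence $\|f_\eta\|_{W^{2,p}}\le CH(L\eta^{n-3})^{1/p}$, which proves item 4.

Finally, take $b<1$ and $\omega(\rho)=\rho\log(e/\rho)$. For points at distance at most $\sqrt\eta$, the quotient defining $\|f_\eta\|_{1,\omega}$ is $O(|\log\eta|^{b-1})$ by the $C^2$ bound. For the remaining pairs it is $O(\sqrt\eta)$ by the $C^1$ bound. This norm dominates each of the Hölder norms, up to a constant. ∎

**Remark 2.** Since $m$ has full support, $\gamma_\eta$ eventually meets every member of any given finite family of nonempty open subsets of $SM$. This is the connecting statement.

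**Theorem 2.** Let $(M,g)$ be as in Theorem 1, and let $\omega$ be one of the moduli in (1). For $f$ in a residual subset of $\mathcal F_\omega$, the metric $e^{2f}g$ has a sequence of locally minimizing closed geodesics that equidistribute with respect to its Liouville measure. In particular, their tangent vectors are dense.

For $\omega(\rho)=\rho\log(e/\rho)$, each of these metrics has a well-defined continuous geodesic flow with a dense orbit.

*Proof.* Fix a distance inducing weak convergence of probability measures on $SM$. Let $m_f$ be the normalized Liouville measure of $e^{2f}g$. It depends continuously on $f$.

Let $\mathcal O_k$ be the interior of the set of $f\in\mathcal F_\omega$ for which some locally minimizing closed geodesic satisfies $\operatorname{dist}(\mu_\gamma,m_f)<1/k$. For smooth $f$, apply Theorem 1 to $e^{2f}g$ with $b<1$. Items 2 and 3 show that $f+f_\eta\in\mathcal O_k$ for small $\eta$. Thus $\mathcal O_k$ is open and dense, and $\bigcap_k\mathcal O_k$ is the required residual set.

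For the logarithmic modulus, the geodesic vector field has modulus of continuity $C\omega$, and $\int_0^1d\rho/\omega(\rho)=\infty$. Osgood's uniqueness criterion gives a continuous flow. If $f\in\bigcap_k\mathcal O_k$, any two nonempty open subsets of $SM$ are met by one closed orbit. The points whose forward orbits enter a given nonempty open set therefore form an open dense set. Intersecting over a countable base gives a dense orbit. ∎

## VI. Application Examples

### A. Closing an orbit of a mechanical system

Consider the Hamiltonian $\frac12|p|_g^2+W(x)$, with $W$ smooth, at an energy $E>\max W$. By the Maupertuis principle, its trajectories are reparametrized geodesics of $2(E-W)g$. Apply Theorem 1 to that metric, and set

$$W_\eta=E-e^{2f_\eta}(E-W).$$

Then $2(E-W_\eta)g$ is the perturbed metric. Moreover, $W_\eta\to W$ in every norm $\|\cdot\|_{1,\omega}$ considered here.

Thus, with at least three degrees of freedom, one periodic orbit can be made to pass near any finite set of states of energy $E$. Only the potential is changed, and the added force is arbitrarily small in the log-Lipschitz norm.

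### B. The round sphere

Let $g$ be the round metric on $S^n$, $n\ge3$. By Theorem 2, there are arbitrarily close conformal metrics, with log-Lipschitz first derivatives, whose geodesic flows are transitive and whose locally minimizing closed geodesics are dense.

Now take a smooth metric sufficiently $C^2$-close to $g$. Its sectional curvatures are at least $\frac12$, so every geodesic segment longer than $\pi\sqrt2$ contains conjugate points. Its geodesic flow is close to the round one, so every closed geodesic is longer than $\frac32\pi$. Since $\frac32\pi>\pi\sqrt2$, none of its closed geodesics is locally minimizing.

Consequently, the $C^2$ bound in Theorem 1 cannot be replaced by $o(1)$ while item 3 is retained. In this sense the range $\alpha<1$ is optimal. The example gives no obstruction to closing alone in the $C^2$ topology.

## VII. Conclusion and Outlook

In dimension at least three, the closing and connecting problems for geodesic flows have a positive answer in every $C^{1,\alpha}$ topology with $\alpha<1$, and in the log-Lipschitz topology. A transverse control realizes a sparse pseudo-orbit as a geodesic. A transverse penalty makes that geodesic persistent, which gives generic density, equidistribution and transitivity.

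The $C^2$ closing problem is not settled here. The present steering uses a tube thinner than the size of the control, whereas $C^2$-smallness would require a much wider one. The penalty step would also have to change, as § VI-B shows. A natural intermediate question is whether the logarithm in Theorem 1 can be removed, which would give closing with uniformly bounded curvature.

## Appendix: Proof of the Trace Inequality

We prove Lemma 2. Passing from a bound on the measure of balls to a trace inequality is a classical method [15]. The details are included to show that no logarithm is lost when $n=3$.

Extend $c$ to $[-4,4]$, and put

$$G=\{\pm\dot c(t):|t|\le4\},\qquad\theta(z)=s+d(z,G),\qquad d\mu=w_{c,s}\,dm.$$

The function $\theta$ is positive, bounded and $1$-Lipschitz.

(Step 1) *Crossing times.* For $\rho\ge s$, we claim that

$$\big|\{t\in[0,1]:d(\pi\varphi_tz,\,c([-2,2]))\le\rho\}\big|\le C\rho/\theta(z).\tag{A.1}$$

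We may assume that $\rho$ is small. Let $t_1<t_2$ belong to this set, and choose $s_i\in[-2,2]$ with $d(\pi\varphi_{t_i}z,c(s_i))\le\rho$.

The map $(x,x')\mapsto\exp_x^{-1}x'$ is uniformly Lipschitz at the distances involved. The vectors $(t_2-t_1)\varphi_{t_1}z$ and $(s_2-s_1)\dot c(s_1)$ are therefore $C\rho$-close. Normalizing them and flowing back for time $t_1$ gives

$$d(z,G)\le C\rho/(t_2-t_1).$$

The set in (A.1) thus has diameter at most $\min\{1,C\rho/d(z,G)\}$. Since $\rho\ge s$, this implies (A.1).

(Step 2) *Measure of balls.* We show that

$$\mu(B(z,\rho))\le Cs^2\rho^{q-1}/\theta(z),\qquad0<\rho\le\theta(z).\tag{A.2}$$

The left side is the integral over $t\in[0,1]$ of the volume of the part of $\varphi_tB(z,\rho)$ lying above the $s$-tube.

Suppose that $\rho\ge s$. By (A.1), the contributing times have measure at most $C\rho/\theta(z)$. At each such time, the base point lies in a set of volume at most $Cs^{n-1}\rho$. For each base point, the direction lies in a set of volume at most $C\rho^{n-1}$. Since $n\ge3$, the product satisfies

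$$s^{n-1}\rho^n\le s^2\rho^{q-2}.$$

Suppose instead that $\rho\le s$. The contributing times then have measure at most $Cs/\theta(z)$, and each contributes at most $C\rho^q\le Cs\rho^{q-1}$. Both cases give (A.2).

(Step 3) *Summation over scales.* Express $u(z)$ as its mean on a ball of radius comparable to $\theta(z)$, plus the differences of its means on successive dyadic balls. Bound each difference by Poincaré's inequality. Cauchy–Schwarz, with the summable weights $(\rho/\theta(z))^{1/2}$, gives

$$u(z)^2\le\frac{C}{\theta(z)^q}\int_{B(z,\theta(z)/2)}u^2\,dm+C\sum_{\rho\le\theta(z)/2}\Big(\frac{\theta(z)}\rho\Big)^{1/2}\rho^{2-q}\int_{B(z,\rho)}|\nabla u|^2\,dm,$$

where $\rho$ runs over dyadic numbers. On these balls, $\theta$ is within a factor $2$ of $\theta(z)$. Integrate with respect to $\mu$, exchange the order of integration, and use (A.2):

$$\int u^2\,d\mu\le Cs^2\int\frac{u^2}{\theta^2}\,dm+Cs^2\int|\nabla u|^2\sum_{\rho\le\theta}(\rho/\theta)^{1/2}\,dm.\tag{A.3}$$

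The last sum is uniformly bounded.

(Step 4) *Hardy's inequality.* The set $G$ consists of two orbit arcs of bounded length. Cover it by a bounded number of flow boxes of fixed size. Their transversals have dimension $D=2n-2\ge4$. Hardy's inequality states that

$$\int_{\mathbb R^D}\frac{h^2}{|x|^2}\,dx\le\frac4{(D-2)^2}\int_{\mathbb R^D}|\nabla h|^2\,dx$$

for compactly supported smooth $h$. Apply it on each transversal after a cutoff, and integrate in the flow direction. Away from $G$, the weight $\theta^{-2}$ is bounded. Hence, uniformly in $c$ and $s$,

$$\int\frac{u^2}{\theta^2}\,dm\le C\big(\|\nabla u\|^2+\|u\|^2\big).$$

Substitution into (A.3) proves (6). ∎
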